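\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\proof}{\noindent{\sc Proof}:\ }
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\vm}{v_{\rm m}}
\newcommand{\hf}{H_{\rm f}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{\sc The universal jump at the infrared threshold:\\
two-well Nelson model, spin-boson model\\ and inverse square Ising chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
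\maketitle

\noindent keywords: Nelson model, spin-boson model, infrared divergence, Thouless effect, functional integrals

\begin{abstract}
\noindent
A particle that tunnels between two wells and is coupled to a scalar field with a short range variable mass is an Ohmic spin-boson model. For such models, and for Ising ferromagnets on $\RR$ or $\ZZ$ with interaction asymptotic to $\alpha/t^2$, we prove that the order parameter at the critical point satisfies $\alpha_cM_c^2=1$. This is the universal jump predicted by Anderson and Yuval. No parameter is assumed to be small. It follows that, at the critical coupling, the ground state with infrared cutoff $\eps$ contains $(\frac12+o(1))\log(1/\eps)$ bosons, whatever the variable mass, the ultraviolet cutoff and the tunneling amplitude.
\end{abstract}

\section{Introduction}
\subsection{Preliminaries}

A particle coupled linearly to a massless field in three dimensions binds infinitely many soft bosons. G\'erard, Hiroshima, Panati and Suzuki \cite{GHPS1} studied this effect for the Nelson model on a static space-time, where the dispersion relation becomes $\sqrt{-\Delta+\vm}$ with a variable mass $\vm$. For small short range $\vm$ they proved that there is no ground state, and that the number of bosons diverges when the infrared regularization is removed. They later located the borderline for the existence of a ground state at $\vm(x)\sim|x|^{-2}$ \cite{GHPS2,GHPS3}.

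When $\vm=0$ the divergence does not depend on the state of the particle, and one coherent shift of the field removes it \cite{Arai}. A variable mass changes this. The softest bosons now couple to $\Psi_0(x)$, where $x$ is the position of the particle and $\Psi_0$ is the zero energy solution of $(-\Delta+\vm)\Psi_0=0$. This function is not constant, so no fixed shift cancels the singularity. The dynamics decides whether a divergence remains, and how large it is.

We determine the size of the divergence at its onset, for a particle confined to two wells. After the mean source has been shifted away, the Hamiltonian is
\begin{equation}\label{H}
H=-\frac\tau2\s_x-h\s_z+\hf+\s_z\big(a^\dagger(v)+a(v)\big),\qquad\tau>0,
\end{equation}
and its pair potential satisfies
\begin{equation}\label{Jintro}
J(t)=2\int|v(k)|^2e^{-t|k|}dk\sim\frac{\alpha}{t^2}\qquad(t\to\infty).
\end{equation}
This is the Ohmic spin-boson model, with the usual normalization of $\alpha$ \cite{Leggett}. Its path measure is an Ising ferromagnet on the line with interaction $J$. The order parameter is $M=-E'(0+)$, where $E(h)$ is the bottom of the spectrum of $H$.

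For the inverse square Ising chain, Thouless \cite{Th} argued that
\begin{equation}\label{dich}
M=0\qquad\mbox{or}\qquad\alpha M^2\geq1 .
\end{equation}
The scaling theory of Anderson, Yuval and Hamann \cite{AYH,AY} predicts that the bound is attained at the critical point:
\begin{equation}\label{jump}
\alpha_cM_c^2=1,
\end{equation}
although $\alpha_c$ and $M_c$ separately depend on all details of the model. See \cite{LM} for numerical evidence.

The existence of a transition was proved by Fr\"ohlich and Spencer \cite{FS}. After partial results in \cite{SS}, the dichotomy \eqref{dich} was proved by Aizenman, Chayes, Chayes and Newman \cite{ACCN}, building on \cite{AN}; see also \cite{DGT}. Imbrie and Newman \cite{IN} showed that $\alpha_c\to1$ when the nearest neighbor coupling tends to infinity, and in that regime they found an ordered phase with infinite susceptibility. The transition and the discontinuity were established for the spin-boson model in \cite{SD,Sp}. Recent results on its ground states are in \cite{HHS1,BHKP}. These works bound the jump from below. To our knowledge \eqref{jump} has not been proved for any fixed interaction.

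We prove the following.
\begin{description}
\item[(1)] Relation \eqref{jump} holds for every positive interaction with $t^2J(t)\to\alpha$, on the line and on the lattice (Theorems \ref{main} and \ref{lattice}).
\item[(2)] Every such model has an interval of couplings with $M>0$ and infinite susceptibility. Under a mild condition on the tail of $J$, the critical magnetization cannot approach $M_c$ faster than $1/\log(1/h)$ as $h\downarrow0$ (Corollary \ref{cor}).
\item[(3)] The number of bosons in the ground state with infrared cutoff $\eps$, divided by $\log(1/\eps)$, converges. The limit is $0$ below the critical coupling, exactly $\frac12$ at it, and larger than $\frac12$ above it (Theorem \ref{number}).
\end{description}
We do not prove the finer predictions of the scaling theory, such as the essential singularity of the correlation length. Our method uses ferromagnetic inequalities and does not cover a particle moving in all of $\RR^3$.

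\subsection{Strategy}

In view of \eqref{dich}, we must show that a model with $\alpha M^2>1$ stays ordered when the coupling is slightly lowered. We write $t^{-2}=\int_0^\infty\om e^{-\om t}d\om$ and, as in the scaling theory, switch on the frequencies in decreasing order. Let $J_\om$ be the interaction with the frequencies below $\om$ removed, and put
$$A(\om)=\om\int_0^\infty e^{-\om t}\av{\s_0\s_t}_{J_\om}dt .$$
The main observation is that Ginibre's inequality for the four point function, integrated against exponentials, closes on $A$:
\begin{equation}\label{flowintro}
-\frac{dA}{d\om}\geq(\alpha A-1)B,
\end{equation}
where $B$ is locally bounded. There is no error term. If $\alpha A\geq1$ at one frequency, then this holds at all lower frequencies, and the model is ordered. Moreover the strict inequality $\alpha A>1$ at a fixed frequency survives a small decrease of the coupling.

It remains to see that $A(\om)$ comes close to $M^2$. The frequencies below $\eps$ have less effect than a magnetic field of size $\alpha\eps$. Hence the model $J_\eps$ in the field $z\eps$ has magnetization close to $M$ when $z>\alpha$. By the Lee-Yang theorem this extends to all $z>0$. Comparing free energies then transfers the information to zero field.

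Section 2 defines the Hamiltonian, and Section 3 collects the properties of its path measure. Section 4 contains the proof of \eqref{jump}. Section 5 computes the number of bosons.

\section{The two-well Nelson model with a variable mass}
\subsection{Generalized eigenfunctions}

\begin{assumption}\label{mass}{\bf (Assumptions on $\vm$ and $\chi$)}
\begin{description}
\item[(1)] $\vm$ is H\"older continuous on $\RR^3$, and $0\leq\vm(x)\leq C(1+|x|)^{-p}$ with $p>3$.
\item[(2)] The ultraviolet cutoff $\chi$ is real, bounded, compactly supported and continuous at $0$, and $\chi(0)\neq0$.
\end{description}
\end{assumption}

For $r\geq0$ let
$$(T_ru)(x)=\int\frac{e^{ir|x-y|}}{4\pi|x-y|}\vm(y)u(y)dy .$$
This operator is compact on the bounded continuous functions, and it is norm continuous in $r$. By \cite{Ikebe}, $1+T_r$ is invertible for $r>0$, and the generalized eigenfunctions of $-\Delta+\vm$ are
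$$\Psi(k,\cdot)=e_k-(1+T_{|k|})^{-1}T_{|k|}e_k,\qquad e_k(x)=e^{ikx}.$$

\begin{lemma}\label{psi}
As $k\to0$, $\Psi(k,x)$ converges to a real solution $\Psi_0(x)$ of $(-\Delta+\vm)\Psi_0=0$ which tends to $1$ at infinity. It is not constant unless $\vm=0$.
\end{lemma}
\proof
If $u=-T_0u$, then $\int\vm|u|^2=-(\vm u,(-\Delta)^{-1}\vm u)\leq0$. Hence $\vm u=0$ and $u=0$. By the Fredholm alternative $1+T_0$ is invertible. Since $T_{|k|}e_k\to T_01$ uniformly, the limit exists and satisfies $\Psi_0=1-T_0\Psi_0$. The remaining statements follow from this equation.
\qed

\subsection{The Hamiltonian}

Let $\mathcal F$ be the boson Fock space over $L^2(\RR^3)$. Put $\hf=\int|k|a^\dagger(k)a(k)dk$ and $\phi(f)=a^\dagger(f)+a(f)$, where $a(f)=a^\dagger(f)^*$. The field at $x$ in the model of \cite{GHPS1} is
$$\Phi(x)=\phi\Big(\chi\,\overline{\Psi(\cdot,x)}/\sqrt{2|k|}\Big).$$
We let the particle occupy two points $x_\pm$, labelled by the eigenvalues $\pm1$ of $\s_z$. The Nelson Hamiltonian on $\mathbb C^2\otimes\mathcal F$ is then
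$$-\frac\tau2\s_x-h_0\s_z+\hf+g\Phi(x_{\s_z}).$$
Here $g\Phi(x_\pm)=\phi(v_+)\pm\phi(v_-)$, with
$$v_\pm(k)=\frac{g\chi(k)}{2\sqrt{2|k|}}\,\overline{\big(\Psi(k,x_+)\pm\Psi(k,x_-)\big)} .$$
The term $\phi(v_+)$ does not involve the particle. As in \cite{Arai} we remove it by passing to the coherent representation $a(k)\to a(k)-v_+(k)/|k|$. Up to a constant this gives \eqref{H}, with $v=v_-$ and $h=h_0+2\,{\rm Re}(v_-,v_+/|k|)$. The dressed wells have equal depth when $h=0$.

\begin{definition}\label{ohmic}{\bf (Ohmic coupling)}
We call $v\in L^2(\RR^3)$ Ohmic with constant $\alpha>0$ if the function $J$ in \eqref{Jintro} has the form
$$J(t)=\int_0^\infty w(\om)\,\om e^{-\om t}d\om,$$
where $w\geq0$ is bounded and $w(\om)\to\alpha$ as $\om\downarrow0$.
\end{definition}
For Ohmic $v$ we have $v/\sqrt{|k|}\in L^2$, so $H$ is self-adjoint on $D(\hf)$ and bounded from below.

\begin{example}\label{nelson}{\rm
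In the two-well Nelson model,
$$w(\om)=\frac{g^2}4\int_{S^2}\chi(\om n)^2|\Psi(\om n,x_+)-\Psi(\om n,x_-)|^2dn .$$
Let $g\neq0$ and $\Psi_0(x_+)\neq\Psi_0(x_-)$. By Lemma \ref{psi} the coupling is Ohmic, with
\begin{equation}\label{alpha}
\alpha=\pi g^2\chi(0)^2\big(\Psi_0(x_+)-\Psi_0(x_-)\big)^2 .
\end{equation}
Such points $x_\pm$ exist precisely when $\vm\neq0$.}
\end{example}

\section{Functional integrations}
\subsection{Path measures}

Let $P$ be the law of the stationary Markov process $(\s_t)_{t\in\RR}$ on $\{\pm1\}$ that changes sign at rate $\tau/2$. An {\it interaction} is a bounded, continuous and integrable function $J\geq0$ on $[0,\infty)$. We write $\|J\|_1=\int_0^\infty J$. Define
$$\av F_{T,J,h}=\frac1{Z_T(J,h)}\mathbb E_P\Big[F\exp\Big(\frac12\iint_{-T<s<t<T}J(t-s)\s_s\s_t\,ds\,dt+h\int_{-T}^T\s_tdt\Big)\Big],$$
where $Z_T$ is the normalization. We put $\av{F;G}=\av{FG}-\av F\av G$ and omit subscripts that are clear from the context.

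These measures are limits of lattice Ising ferromagnets, obtained by discretizing time \cite{SD,Sp}. They therefore inherit the following classical properties. In (1) and (2) the field may be a bounded function of $t$, and $[-T,T]$ may be any bounded interval.

\begin{proposition}\label{classical}
\begin{description}
\item[(1)] {\rm (Ginibre \cite{Gin})} If $h\geq0$ and $\s'$ is an independent copy of $\s$, then $\av{\prod_j(\s_{t_j}\pm\s'_{t_j})}\geq0$ for every choice of times and signs.
\item[(2)] {\rm (FKG \cite{FKG})} Increasing functions of the path are positively correlated.
\item[(3)] {\rm (Lee-Yang \cite{LY})} The zeros of $h\mapsto Z_T(J,h)$ are purely imaginary.
\end{description}
\end{proposition}

Property (1) contains the Griffiths inequalities. For $h\geq0$, products of spins have nonnegative expectations and covariances, and their expectations increase with $J$, $h$ and the interval. Applied to $(\s_0-\s_0')(\s_{s'}-\s'_{s'})(\s_t+\s'_t)(\s_s+\s'_s)$ at $h=0$, it also gives
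\begin{equation}\label{four}
\av{\s_0\s_t;\s_s\s_{s'}}\geq\av{\s_0\s_s}\av{\s_t\s_{s'}}-\av{\s_0\s_{s'}}\av{\s_t\s_s}.
\end{equation}

Let $h\geq0$. By monotonicity the correlation functions converge as $T\to\infty$ to translation invariant limits. Their averages over translations in $[-T,T]$ have the same limits. On a bounded time interval the measures have densities with respect to $P$ that are bounded uniformly in $T$. They therefore converge on bounded local observables to a stationary measure $\mu_{J,h}$, whose expectation we denote by $\av\cdot_{J,h}$. Set
\begin{align*}
m(J,h)&=\av{\s_0}_{J,h},& M(J)&=\lim_{h\downarrow0}m(J,h),\\
S(J,h)&=\int_\RR\av{\s_0;\s_t}_{J,h}dt,&\Gamma_\om(J,h)&=\om\int_0^\infty e^{-\om t}\av{\s_0\s_t}_{J,h}dt,
\end{align*}
and $\Gamma_\om(J)=\Gamma_\om(J,0)$.

\begin{lemma}\label{basic}
\begin{description}
\item[(1)] If $J'\leq J$, then $m(J,h)\leq m(J',h+\|J-J'\|_1)$.
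\item[(2)] $m(J,\cdot)$ extends to an analytic function on ${\rm Re}\,h>0$ with nonnegative real part.
\item[(3)] $\int_0^hS(J,h')dh'\leq m(J,h)-M(J)$ for $h>0$.
\item[(4)] $\limsup_{\om\downarrow0}\Gamma_\om(J)\leq M(J)^2$.
\end{description}
\end{lemma}
\proof
(1) Add to the exponent the term
$$\frac\theta2\iint_{-T<s<t<T}(J-J')(t-s)\,(\s_s+\s_t-\s_s\s_t)\,ds\,dt,\qquad0\leq\theta\leq1 .$$
It is an increasing function of $\s$, so $\av{\s_0}$ increases with $\theta$ by the FKG inequality. At $\theta=1$ the interaction is $J'$ and the field is at most $h+\|J-J'\|_1$.

(2) The function $Z_T$ is even and entire of exponential type. By the Lee-Yang theorem, $Z_T(h)=Z_T(0)\prod_j(1+h^2/t_j^2)$ with real $t_j$. Hence $Z_T'/(2TZ_T)$ has nonnegative real part in the right half plane. It converges to $m(J,h)$ for $h>0$. Such functions form a normal family, so Vitali's theorem applies.

(3) Integrate $\partial_h\av{\s_0}_T=\int_{-T}^T\av{\s_0;\s_t}_Tdt$ over $[h_1,h]$, apply Fatou's lemma, and let $h_1\downarrow0$.

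(4) We have $\Gamma_\om(J)\leq\Gamma_\om(J,h)\leq m(J,h)^2+\om S(J,h)$. By (3), $S(J,h)$ is finite for almost every $h>0$. Let $\om\downarrow0$ and then $h\downarrow0$.
\qed

\subsection{Functional integral representations}

Let $v$ be Ohmic. Let $H_\eps$ be the operator \eqref{H} with $h=0$ and with the modes $|k|<\eps$ omitted. Its pair potential is
\begin{equation}\label{Jeps}
J_\eps(t)=J(t)-\int_0^\eps w(\om)\,\om e^{-\om t}d\om .
\end{equation}
The following consequences of the Feynman-Kac formula are well known \cite{Sp,HHL,HHS2}. They are not used in Section 4.

\begin{proposition}\label{FK}
We have $E(h)=-\frac\tau2-\lim_{T\to\infty}\frac1{2T}\log Z_T(J,h)$, and hence $-E'(0+)=M(J)$. For $\eps>0$, $H_\eps$ has a unique normalized ground state $\varphi_\eps$ up to a phase. If $E_\eps$ is its energy, then
$$(\s_z\varphi_\eps,e^{-t(H_\eps-E_\eps)}\s_z\varphi_\eps)=\av{\s_0\s_t}_{J_\eps,0},\qquad t\geq0.$$
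\end{proposition}

\section{The universal jump}
\subsection{A criterion for long range order}

Let
$$K_\eps(t)=\int_0^\eps\om e^{-\om t}d\om .$$
Then $0<K_\eps(t)\leq\min(t^{-2},\eps^2/2)$ and $\|K_\eps\|_1=\eps$. The next lemma is the precise form of \eqref{flowintro}.

\begin{lemma}\label{flow}
Let $J_*$ be an interaction and let $\alpha,\eps>0$. For $0<\om\leq\eps$ put $J_\om=J_*+\alpha(K_\eps-K_\om)$, $G_\om(t)=\av{\s_0\s_t}_{J_\om,0}$ and
$$A(\om)=\Gamma_\om(J_\om),\qquad B(\om)=\int_0^\infty(1-\om t)e^{-\om t}G_\om(t)dt .$$
Then for $0<\om_1<\om_2\leq\eps$,
\begin{equation}\label{flowineq}
A(\om_1)-A(\om_2)\geq\int_{\om_1}^{\om_2}\big(\alpha A(\om)-1\big)B(\om)\,d\om .
\end{equation}
\end{lemma}
\proof
Define $A_T$ and $B_T$ in the same way with $\av\cdot_{T,J_\om,0}$. Since $-\partial_\om J_\om(t)=\alpha\om e^{-\om t}$,
$$-A_T'(\om)=-B_T(\om)+\frac{\alpha\om^2}2\int_0^\infty dt\iint_{-T<s<s'<T}e^{-\om(t+s'-s)}\av{\s_0\s_t;\s_s\s_{s'}}_T\,ds\,ds'.$$
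The integrand is nonnegative. We keep only the region where $(0,t)$ and $(s,s')$ overlap,
$$D=\{(t,s,s'):\ \min(t,s')>\max(0,s)\},$$
and apply \eqref{four} there. The weight $e^{-\om(t+s'-s)}$ is integrable on $D$. Integrating in $\om$ and letting $T\to\infty$, we obtain by dominated convergence
$$A(\om_1)-A(\om_2)\geq\int_{\om_1}^{\om_2}\Big(-B+\frac{\alpha\om^2}2(I_1-I_2)\Big)d\om,$$
where
$$I_1=\int_De^{-\om(t+s'-s)}G_\om(s)G_\om(t-s'),\qquad I_2=\int_De^{-\om(t+s'-s)}G_\om(s')G_\om(t-s).$$
Both integrals can be expressed through
$$\gamma=\int_0^\infty e^{-\om t}G_\om(t)dt,\qquad\gamma_1=\int_0^\infty te^{-\om t}G_\om(t)dt .$$

In $I_1$ use the variables $\xi=s$, $\eta=t-s'$ and $\ell=\min(t,s')-\max(0,s)$. They map $D$ bijectively onto $\RR^2\times(0,\infty)$ and preserve the measure. Moreover $t+s'-s=2\ell+|\xi|+|\eta|$. Since $G_\om$ is even,
$$I_1=\frac{(2\gamma)^2}{2\om}.$$
In $I_2$ use $X=s'$, $Y=t-s$ and $t$. Then $D=\{X>0,\ Y>0,\ 0<t<X+Y\}$ and $t+s'-s=X+Y$. Thus
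$$I_2=\int_0^\infty\!\!\int_0^\infty(X+Y)e^{-\om(X+Y)}G_\om(X)G_\om(Y)\,dX\,dY=2\gamma\gamma_1 .$$
Since $A=\om\gamma$ and $B=\gamma-\om\gamma_1$, we get $\frac{\om^2}2(I_1-I_2)=AB$.
\qed

\begin{theorem}\label{criterion}
Let $J_*$ be an interaction, let $\alpha,\eps>0$, and suppose that $\alpha\Gamma_\eps(J_*)\geq1$. Then
$$\alpha M(J_*+\alpha K_\eps)^2\geq1 .$$
\end{theorem}
\proof
Put $u=\alpha A-1$, so that $u(\eps)\geq0$. Note that $|B(\om)|\leq2/\om$. By \eqref{flowineq}, the function $u(\om)-\alpha\int_\om^\eps uB$ is nonincreasing. Hence $u$ has locally bounded variation, and $du+\alpha uB\,d\om\leq0$. It follows that $u(\om)\exp(-\alpha\int_\om^\eps B)$ is nonincreasing, and so $u\geq0$ on $(0,\eps]$. By the Griffiths inequalities,
$$\alpha\Gamma_\om(J_*+\alpha K_\eps)\geq\alpha A(\om)\geq1,\qquad0<\om\leq\eps .$$
Now apply Lemma \ref{basic} (4).
\qed

\begin{example}{\rm
For $J_*=0$ we have $\Gamma_\Lambda(0)=\Lambda/(\Lambda+\tau)$. The spin-boson model with the sharp cutoff $w=\alpha1_{[0,\Lambda]}$ is therefore ordered whenever $\alpha\geq1+\tau/\Lambda$.}
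\end{example}

\subsection{The model with infrared cutoff}

We now show that the quantity in Theorem \ref{criterion} recovers the full magnetization.

\begin{lemma}\label{saturation}
Let $J$ be an interaction. Let $w\geq0$ be bounded and measurable, with $w(\om)\to w_0>0$ as $\om\downarrow0$. Suppose that $J_\eps$, defined by \eqref{Jeps}, is nonnegative for small $\eps$. Then
\begin{description}
\item[(1)] $\displaystyle\lim_{\eps\downarrow0}m(J_\eps,z\eps)=M(J)$ for every $z>0$;
\item[(2)] $\displaystyle\lim_{\eps\downarrow0}\frac1\eps\int_0^\eps\Gamma_\om(J_\om)\,d\om=M(J)^2$.
\end{description}
\end{lemma}
\proof
(1) We have $\|J-J_\eps\|_1\leq\eps\sup w$. For $z>\sup w$, Lemma \ref{basic} (1) and the Griffiths inequalities give
$$M(J)\leq m(J_\eps,z\eps)\leq m(J,z\eps).$$
This proves the claim for such $z$. By Lemma \ref{basic} (2), the functions $z\mapsto m(J_\eps,z\eps)$ form a normal family in ${\rm Re}\,z>0$. By Vitali's theorem they converge to the constant $M(J)$ in the whole half plane.

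(2) Differentiate $\log Z_T(J_\om,h)$ in $\om$, divide by $2T$, and integrate over $(0,\eps)$. Dominated convergence gives, for $h\geq0$,
$$\lim_{T\to\infty}\frac1{2T}\log\frac{Z_T(J,h)}{Z_T(J_\eps,h)}=\frac12\int_0^\eps w(\om)\Gamma_\om(J_\om,h)\,d\om .$$
For every interaction, $Z_T(\cdot,0)\leq Z_T(\cdot,h)\leq e^{2Th}Z_T(\cdot,0)$. Moreover, for $\om\leq\eps$,
$$\Gamma_\om(J_\om,h)\geq m(J_\om,h)^2\geq m(J_\eps,h)^2.$$
Comparing the fields $0$ and $h$, we find
$$\int_0^\eps w(\om)\Gamma_\om(J_\om)\,d\om\geq m(J_\eps,h)^2\int_0^\eps w(\om)\,d\om-2h .$$
Take $h=z\eps$. By (1), the lower limit of the average in (2) is at least $M(J)^2-2z/w_0$, and $z>0$ is arbitrary. The upper limit is at most $M(J)^2$ by Lemma \ref{basic} (4), because $J_\om\leq J$.
\qed

\subsection{A lower bound on the susceptibility}

The next proposition is a version of the energy-entropy argument of Thouless \cite{Th,SS}. It implies \eqref{dich}, and power bounds of the kind obtained in \cite{IN}. We give the proof because it covers all our interactions and is accurate enough to detect the logarithmic correction at the critical point.

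In this subsection $J$ is fixed and dropped from the notation. We suppose that $t^2J(t)\to\alpha\in(0,\infty)$. For $0<\om\leq1$ and $L\geq1$ put
$$q_\om=(1+\log(1/\om))^2,\qquad\bar m_\om=m(2q_\om\om),$$
$$\rho(L)=\int_0^\infty\min(t,L)\,|J(t)-\alpha K_1(t)|\,dt .$$
Then $\bar m_\om\to M$ as $\om\downarrow0$, and $\rho(L)=o(\log L)$ as $L\to\infty$.

\begin{proposition}\label{flip}
If $M>0$, there is $c>0$ such that for all small $h>0$,
\begin{equation}\label{Sbound}
hS(h)\geq c\exp\Big(-2\int_h^1(\alpha\bar m_\om^2-1)\frac{d\om}\om-2\rho(1/h)\Big).
\end{equation}
\end{proposition}
\proof
Let $\mu=\mu_{J,h}$ and $L=1/h$. We reverse the path on $[a,b)$, with
$$a\in U_1=[0,ML/4],\qquad b\in U_2=[L-ML/4,L],$$
and denote the result by $\s^{ab}$. Note that $b-a\geq L/2$.

{\it Step 1: good endpoints.} Call $y\in\RR$ good for $\s$ if
$$\int_y^{y+r}\s_tdt\geq\frac{Mr}2\quad\mbox{and}\quad\int_{y-r}^y\s_tdt\geq\frac{Mr}2\qquad\mbox{for all }r>0 .$$
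Apply the maximal ergodic inequality to $1-\s_t\geq0$. Each of the two conditions fails with probability at most $(1-M)/(1-M/2)\leq1-M/2$. Let $\mathcal G_{ab}$ be the event that $a$ and $b$ are good. It is the intersection of four increasing events, so by the FKG inequality
$$\mu(\mathcal G_{ab})\geq p_0:=(M/2)^4 .$$

{\it Step 2: the endpoints can be recovered.} For a given path $\s$, at most one pair $(a,b)\in U_1\times U_2$ satisfies $\s^{ab}\in\mathcal G_{ab}$. Indeed, suppose that $(a,b)$ and $(a',b')$ both do, with $a<a'$. Then $\int_a^{a'}\s$ is negative by the first pair and positive by the second. The same argument applies to $b$. If such a pair exists, then $\int_a^b\s<0$, and hence $\int_0^L\s\leq ML/2$.

The reversal multiplies the Gibbs weight by $e^{-\mathcal E_{ab}}$, where
$$\mathcal E_{ab}=\int_{[a,b]}ds\int_{[a,b]^c}dt\,J(|t-s|)\s_s\s_t+2h\int_a^b\s_tdt .$$
Under $P$ the jump times form a Poisson process of rate $\tau/2$. The Mecke formula therefore gives, for measurable $F\geq0$,
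$$\Big\langle\sum_{a<b\ {\rm jump\ times}}F(\s,a,b)\Big\rangle=\frac{\tau^2}4\iint_{a<b}\av{F(\s^{ab},a,b)e^{-\mathcal E_{ab}}}\,da\,db .$$
For bounded local $F$ this follows from the finite volume identity, since $J$ is integrable. It extends to general $F$ by a monotone class argument. Let $F$ be the indicator of $\{a\in U_1,\ b\in U_2,\ \s^{ab}\in\mathcal G_{ab}\}$. Then
\begin{equation}\label{count}
\frac{\tau^2}4\int_{U_1}\!da\int_{U_2}\!db\,\av{1_{\mathcal G_{ab}}e^{-\mathcal E_{ab}}}\leq\mu\Big(\int_0^L\s\leq\frac{ML}2\Big)\leq\frac{4hS(h)}{M^2}.
\end{equation}
The last step is Chebyshev's inequality, since $\int_0^L\s$ has mean at least $ML$ and variance at most $LS(h)$.

{\it Step 3: the energy.} Define the left and right averages
$$l_\om(y)=\om\int_0^\infty e^{-\om t}\s_{y-t}dt,\qquad r_\om(y)=\om\int_0^\infty e^{-\om t}\s_{y+t}dt .$$
If $y$ is good, integration by parts shows that both lie in $[0,1]$. Write
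$$J=(J-\alpha K_1)+\alpha K_h+\alpha(K_1-K_h).$$
The first two terms contribute at most $2\rho(L)$ and $2\alpha$ to $\mathcal E_{ab}$, and the field contributes at most $2$. In the third term, the frequency $\om$ couples $[a,b]$ to $(-\infty,a)$ with energy
$$\frac\alpha\om\,l_\om(a)\big(r_\om(a)-e^{-\om(b-a)}r_\om(b)\big),$$
and similarly to $(b,\infty)$. On $\mathcal G_{ab}$ we thus have
\begin{equation}\label{energy}
\mathcal E_{ab}\leq\alpha\sum_{y=a,b}\int_h^1l_\om(y)r_\om(y)\frac{d\om}\om+2\rho(L)+2\alpha+2 .
\end{equation}

Let $f\geq0$ be bounded and integrable. Switching on the field $f$ gradually and using the Griffiths inequalities, we get
$$\av{e^{\int f\s}}\leq\exp\Big(m(h+\sup f)\int f\Big).$$
For $\om\geq h$ this gives $\av{e^{q_\om(r_\om(y)-\bar m_\om)}}\leq1$, and hence $\av{(r_\om(y)-\bar m_\om)_+}\leq1/q_\om$. The same holds for $l_\om$. Since $\int_0^1d\om/(\om q_\om)=1$, the variable
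$$Y=\sum_{y=a,b}\int_h^1\big[(l_\om(y)-\bar m_\om)_++(r_\om(y)-\bar m_\om)_+\big]\frac{d\om}\om$$
has mean at most $4$. The event $\mathcal G_{ab}\cap\{Y\leq8/p_0\}$ therefore has probability at least $p_0/2$.

For numbers in $[0,1]$ we have $lr\leq\bar m^2+(l-\bar m)_++(r-\bar m)_+$. On the above event, \eqref{energy} then yields
$$\mathcal E_{ab}\leq2\alpha\int_h^1\bar m_\om^2\frac{d\om}\om+2\rho(L)+C,$$
with $C$ independent of $h$, $a$ and $b$. Insert this into \eqref{count}. Since $|U_1||U_2|=(M/4)^2\exp(2\int_h^1d\om/\om)$, we obtain \eqref{Sbound}.
\qed

\begin{corollary}\label{thouless}
If $M>0$, then $\kappa:=\alpha M^2\geq1$, and $m(h)-M\geq h^{2(\kappa-1)+o(1)}$ as $h\downarrow0$.
\end{corollary}
\proof
By \eqref{Sbound}, $S(h)\geq h^{2\kappa-3+o(1)}$. By Lemma \ref{basic} (3), $S$ is integrable at $0$, which forces $\kappa\geq1$. The same lemma gives the second statement.
\qed

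\subsection{The critical point}

\begin{assumption}\label{assJ}{\bf (Assumptions on $J$)}
$J$ is a strictly positive interaction, and $t^2J(t)\to\alpha\in(0,\infty)$ as $t\to\infty$.
\end{assumption}
The pair potential of every Ohmic coupling satisfies this assumption. Let
$$\lambda_c=\inf\{\lambda>0:\ M(\lambda J)>0\}.$$

\begin{theorem}\label{main}{\bf (Universal jump)}
Suppose Assumption \ref{assJ}, and let $\tau>0$ be arbitrary. Then $0<\lambda_c<\infty$ and
$$\lambda_c\,\alpha\,M(\lambda_cJ)^2=1 .$$
\end{theorem}
\proof
Let $0<\alpha'<\alpha$. Since $K_\eps\leq\min(t^{-2},\eps^2/2)$ and $J$ is strictly positive,
\begin{equation}\label{dom}
J\geq\alpha'K_\eps\qquad\mbox{for all small }\eps .
\end{equation}
For such $\eps$ and $\lambda>1$ we have $\lambda J\geq J+(\lambda-1)\alpha'K_\eps$. Since $\Gamma_\eps(J)>0$, Theorem \ref{criterion} gives $M(\lambda J)>0$ for large $\lambda$. Thus $\lambda_c<\infty$.

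For $\lambda>\lambda_c$, Corollary \ref{thouless} gives $\lambda\alpha M(\lambda J)^2\geq1$. In particular $\lambda_c\geq1/\alpha$. By Lemma \ref{basic} (1),
$$M(\lambda_cJ)\leq M(\lambda J)\leq m\big(\lambda_cJ,\,2(\lambda-\lambda_c)\|J\|_1\big).$$
Hence $M(\lambda J)\to M(\lambda_cJ)$ as $\lambda\downarrow\lambda_c$, and so $\lambda_c\alpha M(\lambda_cJ)^2\geq1$.

For the opposite inequality, replace $J$ by $\lambda_cJ$, so that $\lambda_c=1$. Suppose that $\alpha M(J)^2>1$, and choose $\alpha'<\alpha$ with $\alpha'M(J)^2>1$. By \eqref{dom} we can apply Lemma \ref{saturation} with $w=\alpha'$. It provides an $\eps>0$ such that
$$J_\eps=J-\alpha'K_\eps\geq0,\qquad\alpha'\Gamma_\eps(J_\eps)>1 .$$
The function $\lambda\mapsto\Gamma_\eps(\lambda J_\eps)$ is the supremum over $T$ of its finite volume versions, which are continuous. It is therefore lower semicontinuous, and $\lambda\alpha'\Gamma_\eps(\lambda J_\eps)>1$ for some $\lambda<1$. Since
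$$\lambda J=\lambda J_\eps+\lambda\alpha'K_\eps,$$
Theorem \ref{criterion} gives $M(\lambda J)>0$. This contradicts $\lambda_c=1$.
\qed

\begin{corollary}\label{cor}
Suppose Assumption \ref{assJ}.
\begin{description}
\item[(1)] There is $\lambda_1>\lambda_c$ such that, for $\lambda_c\leq\lambda<\lambda_1$, we have $M(\lambda J)>0$ and
$$\lim_{h\downarrow0}\frac{m(\lambda J,h)-M(\lambda J)}h=\infty .$$
\item[(2)] If $\int_1^\infty t\,|J(t)-\alpha t^{-2}|\,dt<\infty$, then
$$\limsup_{h\downarrow0}\ \big(\lambda_c\alpha\,m(\lambda_cJ,h)^2-1\big)\log(1/h)\geq1 .$$
\end{description}
\end{corollary}
\proof
(1) By Theorem \ref{main} and the right continuity shown in its proof, $\lambda\alpha M(\lambda J)^2<3/2$ for $\lambda\geq\lambda_c$ close to $\lambda_c$. Apply Corollary \ref{thouless}.

(2) We may take $\lambda_c=1$. The hypothesis makes $\rho$ bounded. Suppose that the upper limit is less than $1$. Then there is $\theta\in(\frac12,1)$ with $\alpha\bar m_\om^2-1\leq\theta/\log(1/\om)$ for small $\om$. By \eqref{Sbound}, $S(h)\geq c\,h^{-1}(\log(1/h))^{-2\theta}$. Lemma \ref{basic} (3) then gives
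$$m(h)-M\geq c'(\log(1/h))^{1-2\theta}.$$
Since $\alpha M^2=1$ and $\theta<1$, the upper limit is infinite, a contradiction.
\qed

\subsection{The Ising chain}

We now replace $\RR$ by $\ZZ$, $P$ by the law of independent symmetric signs, and time integrals by sums. Integrals over $(0,\infty)$ become sums over $n\geq1$. The Gibbs weight is
$$\exp\Big(\frac12\sum_{i<j}J(j-i)\s_i\s_j+h\sum_i\s_i\Big).$$

\begin{theorem}\label{lattice}
Let $J(n)>0$ for all $n\geq1$, and let $n^2J(n)\to\alpha\in(0,\infty)$. Then Theorem \ref{main} and Corollary \ref{cor} hold on $\ZZ$. In particular, for the weight $\exp(\beta\sum_{i<j}\s_i\s_j/(j-i)^2)$, the spontaneous magnetization at the critical point is
$$M(\beta_c)=(2\beta_c)^{-1/2}.$$
\end{theorem}
\proof
Proposition \ref{classical}, inequality \eqref{four} and Lemma \ref{basic} hold as stated, and now $\|K_\eps\|_1\leq\eps$. Three computations change.

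{\it Lemma \ref{flow}.} The same substitutions, with integer variables, give
$$I_1=\frac{(1+2\gamma)^2}{e^{2\om}-1},\qquad I_2=2\gamma\gamma_1-\gamma^2 .$$
Since $G_\om\leq1$, we have $1\geq(e^\om-1)\gamma$. Therefore $I_1\geq\gamma^2\coth(\om/2)\geq2\gamma^2/\om$, and $\frac{\om^2}2(I_1-I_2)\geq AB$. Hence \eqref{flowineq} and Theorem \ref{criterion} remain valid.

{\it Lemma \ref{saturation}.} The lower bound on $\Gamma_\om(J_\om,h)$ acquires the factor $\om/(e^\om-1)$, which tends to $1$.

{\it Proposition \ref{flip}.} Take $L=\lceil1/h\rceil$ and integer $a,b$. The reversal on $[a,b)$ preserves the a priori measure. The Mecke formula is thus replaced by the same identity with sums over all integer pairs on both sides, and with $1$ in place of $\tau^2/4$. The averages become
$$r_\om(y)=(1-e^{-\om})\sum_{j\geq0}e^{-\om j}\s_{y+j},\qquad l_\om(y)=(1-e^{-\om})\sum_{j\geq0}e^{-\om j}\s_{y-1-j}.$$
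The factor $1/\om$ in the energy at frequency $\om$ becomes $\om/(4\sinh^2(\om/2))\leq1/\om$. So \eqref{energy} holds with a larger additive constant.

The remaining arguments are unchanged. The last statement is the case $J(n)=2/n^2$, $\lambda=\beta$.
\qed

\section{The number of bosons in the ground state}

We return to the Hamiltonian $H_\eps$ and its ground state $\varphi_\eps$. Let $N$ be the number operator.

\begin{lemma}\label{N}
Let $v$ be Ohmic with constant $\alpha$ and pair potential $J$. Then
$$\lim_{\eps\downarrow0}\frac{(\varphi_\eps,N\varphi_\eps)}{\log(1/\eps)}=\frac{\alpha M(J)^2}2 .$$
\end{lemma}
\proof
Let $\nu_\eps$ be the spectral measure of $H_\eps-E_\eps$ in the unit vector $\s_z\varphi_\eps$. The pull through formula
$$a(k)\varphi_\eps=-v(k)(H_\eps-E_\eps+|k|)^{-1}\s_z\varphi_\eps,\qquad|k|\geq\eps,$$
gives
$$(\varphi_\eps,N\varphi_\eps)=\frac12\int_\eps^\infty d\om\,w(\om)\int\Big(\frac1{E+\om}-\frac E{(E+\om)^2}\Big)d\nu_\eps(E).$$
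The second term contributes at most $\frac12\sup w$ in absolute value. By Proposition \ref{FK}, $\int(E+\om)^{-1}d\nu_\eps=\Gamma_\om(J_\eps)/\om$. Since $w(\om)\to\alpha$,
$$(\varphi_\eps,N\varphi_\eps)=\frac\alpha2\int_\eps^1\Gamma_\om(J_\eps)\frac{d\om}\om+o(\log(1/\eps)).$$
For $\om\geq\eps$ the Griffiths inequalities give $\Gamma_\om(J_\om)\leq\Gamma_\om(J_\eps)\leq\Gamma_\om(J)$. The upper bound now follows from Lemma \ref{basic} (4).

For the lower bound put $\bar A(\om)=\om^{-1}\int_0^\om\Gamma_{\om'}(J_{\om'})d\om'$. Integration by parts gives
$$\int_\eps^1\Gamma_\om(J_\om)\frac{d\om}\om=\int_\eps^1\bar A(\om)\frac{d\om}\om+O(1),$$
and $\bar A(\om)\to M(J)^2$ by Lemma \ref{saturation}.
\qed

\begin{theorem}\label{number}
Let $\tau>0$ and $v=gv_1$, where $v_1$ is Ohmic and $g>0$. There is $g_c\in(0,\infty)$ such that
$$\lim_{\eps\downarrow0}\frac{(\varphi_\eps,N\varphi_\eps)}{\log(1/\eps)}\quad
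\begin{cases}=0,&g<g_c,\\[1mm]=\frac12,&g=g_c,\\[1mm]>\frac12,&g>g_c.\end{cases}$$
This applies to the two-well Nelson model under Assumption \ref{mass} whenever $\Psi_0(x_+)\neq\Psi_0(x_-)$. Its order parameter at $g_c$ is
$$M_c=\frac1{\sqrt\pi\,g_c\,|\chi(0)|\,|\Psi_0(x_+)-\Psi_0(x_-)|}.$$
\end{theorem}
\proof
The pair potential is $g^2J_1$, where $J_1$ is that of $v_1$. Let $g_c^2$ be the critical value $\lambda_c$ for $J_1$. The first statement follows from Theorem \ref{main} and Lemma \ref{N}, because $M$ is nondecreasing in $g$ and $\alpha$ is proportional to $g^2$. The formula for $M_c$ follows from \eqref{alpha}.
\qed

\end{document}
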